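\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{The limiting cycle structure of Mallows permutation model with the $L^2$ distance in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mallows permutation model with the $L^2$ distance gives a permutation $\sigma$ the weight $\exp(-\beta\sum_x|\sigma(x)-x|^2)$. When the permuted objects are the sites of the grid $[n]^2$, it is the standard lattice model of spatial random permutations.

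In this paper, we find the limit laws of its cycle lengths as $\beta\to0$. Suppose that $n\sqrt\beta\to\infty$ and $(\beta/\pi)\log n^2\to T\in[0,\infty]$. The logarithm of the length of the cycle through a random site, multiplied by $\beta/\pi$, converges to a standard exponential variable truncated at $T$. For $T<\infty$, the sorted cycle lengths divided by $n^2$ converge to $e^{-T}$ times the Poisson--Dirichlet law with parameter $1$, and the same law describes how the cycles share every large subsquare. The proofs rest on asymptotically exact estimates for a family of correlation functions, which hold uniformly in $n$.
\end{abstract}

\section{Introduction}

Borodin, Diaconis, and Fulman \cite{BDF} asked for the distribution of the longest increasing subsequence and of the cycle structure under Mallows permutation models. For the $L^1$ and $L^2$ distances on $[n]$, Zhong \cite{Z1} proved laws of large numbers for the first statistic. For the $L^1$ distance, he also found the order of the cycle lengths, and a Poisson--Dirichlet limit when $\beta\ll n^{-1/2}$ \cite{Z2}. These models penalize displacement in space, so they make sense in any dimension. We study the cycle structure of the $L^2$ model in the plane.

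Let $\Lambda=[n]^2$ and $\beta>0$. For a permutation $\sigma$ of $\Lambda$, let
\[
\PP(\sigma)=Z^{-1}\prod_{x\in\Lambda}P(x,\sigma(x)),\qquad P(x,y)=e^{-\beta|x-y|^2},
\]
where $Z=\per P$ is the normalizing constant. We call $x\to\sigma(x)$ a \emph{jump}. The model goes back to Feynman's discussion of liquid helium \cite{Fey}.

In one dimension, the band structure is described in \cite{FM} and the localization of cycles in \cite{Z2,DH}. If the sites are averaged over a continuous box, the model can be solved, and Poisson--Dirichlet cycles appear in dimension three and higher \cite{BU}. For the cubic lattice the same law was observed numerically \cite{GLU}; see \cite{KTW} for recent results on long-range order. In the plane, the simulations of Betz \cite{Betz} indicate a Kosterlitz--Thouless phase for small $\beta$, in which the long cycles have a fractal dimension that is linear in $\beta$. Taggi and Wu \cite{TW} excluded macroscopic cycles in the planar model with nearest-neighbour jumps. We know of no earlier limit law for the cycle lengths of the planar model on the scales where the loss of mass to short cycles is visible.

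Throughout the paper, $W=\beta^{-1/2}$ is the typical length of a jump and $\mu=\pi W^2$. The cycle through $x$ is $\cC_x$, and $x\leftrightarrow y$ means $y\in\cC_x$. A \emph{square} of side $R$ is a translate of $[R]^2$. The letters $C,c$ denote positive constants, which are absolute unless stated otherwise. We write $\mathrm{PD}(1)$ for the Poisson--Dirichlet law with parameter $1$, that is, the limit law of the sorted and normalized cycle lengths of a uniform permutation.

\subsection{Main results}

The first theorem describes the cycle through a typical site.

\begin{theorem}\label{T1}
Let $\beta=\beta_n\to0$ satisfy $n\sqrt\beta\to\infty$ and $(\beta/\pi)\log n^2\to T\in[0,\infty]$. Let $U$ be uniform on $\Lambda$ and independent of $\sigma$. Then
\[
\frac\beta\pi\log|\cC_U|\xrightarrow{d}\min\{\zeta,T\},
\]
where $\zeta$ is exponential with mean $1$.
\end{theorem}

The second theorem describes the largest cycles, as seen from any square.

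\begin{theorem}\label{T2}
Let $\beta=\beta_n\to0$, and let $B=B_n\subseteq\Lambda$ be squares with $\beta|B|\to\infty$ and $(\beta/\pi)\log|B|\to s\in[0,\infty)$. Let $p_1\ge p_2\ge\cdots$ be the fractions of $B$ occupied by the cycles of $\sigma$. Then, in the sense of finite-dimensional distributions,
\[
(p_1,p_2,\dots)\xrightarrow{d}e^{-s}(V_1,V_2,\dots),\qquad (V_i)\sim\mathrm{PD}(1).
\]
\end{theorem}

For $B=\Lambda$ and $T<\infty$, the macroscopic cycles thus carry a deterministic fraction $e^{-T}$ of the sites. Their total length is asymptotic to $n^{2-2\beta/\pi}$, in line with the linear law observed in \cite{Betz}. Both theorems are derived from an estimate for the following quantities.

\begin{definition}
A \emph{charge configuration} $(X,q)$ consists of distinct sites $x_1,\dots,x_k$ and signs $q_j=\pm1$ with $\sum_jq_j=0$. Let $I$ be the multiset obtained from $\Lambda$ by doubling the sites with $q_j=1$ and deleting those with $q_j=-1$. Define $J$ in the same way with the signs reversed. We set
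\[
G(X,q)=\frac{\per (P(a,b))_{a\in I,b\in J}}{Z},\qquad
\cE(X,q)=-\frac{2\beta}{\pi}\sum_{i\ne j}q_iq_j\log|x_i-x_j|.
\]
\end{definition}

\begin{theorem}\label{T3}
For every $k$ and $\epsilon>0$ there is $L$ with the following property. Suppose that $W\ge L$, that $D\subseteq\Lambda$ is a square of side $R\ge LW$, and that $x_1,\dots,x_k\in D$ are at distance at least $\epsilon R$ from $\ZZ^2\setminus D$. Then
\[
|\log G(X,q)+\cE(X,q)|\le\epsilon(1+\beta\log R).
\]
\end{theorem}

For $k=2$ we have $G=2\PP(x_1\leftrightarrow x_2)$. Theorem \ref{T3} is uniform in $n$, so at fixed small $\beta$ this probability decays algebraically in the bulk, with exponent $(4/\pi+o(1))\beta$. We do not obtain the limit laws at fixed $\beta$, and we do not treat the $L^1$ distance.

The upper bound in Theorem \ref{T3} is a version of the complex translation of McBryan and Spencer \cite{MS}. For the lower bound we count the jumps between small cells, which gives an integer flow with multinomial weights, as in \cite{KP}. Auxiliary variables, in the spirit of \cite{ES} and of the hit and run algorithms used in \cite{Z1}, turn it into a real flow that is constrained only on a sparse set. The plan of removing the constraints scale by scale and then adding a real flow is due to Fr\"ohlich and Spencer \cite{FS}, and our treatment of sparse sets follows \cite{DRS}. The removal step used here, Proposition \ref{P:step}, needs only positive measures and log-concavity. The link between split-merge invariance and $\mathrm{PD}(1)$ goes back to \cite{Sch,GLU}, and the use of coloured cycles to \cite{Toth,Uel}.

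Section \ref{S2} contains background and preliminary results. The two bounds in Theorem \ref{T3} are proved in Sections \ref{S3} and \ref{S4}. Theorems \ref{T2} and \ref{T1} are proved in Sections \ref{S5} and \ref{S6}.

\section{Background and preliminary results}\label{S2}

From now on $W\ge1$ and $n\ge2W$.

\subsection{Permanents and Gaussian fields}

For vectors in a Hilbert space, the inequality of Marcus and Newman \cite{MN} states that
\begin{equation}\label{MN}
|\per(\langle v_i,u_j\rangle)|^2\le\per(\langle v_i,v_j\rangle)\,\per(\langle u_i,u_j\rangle).
\end{equation}
The matrix $P$ is a Gram matrix. Let $\phi^1,\phi^2$ be independent centered Gaussian fields on $\Lambda$ with covariance $P/2$. Put $\phi=(\phi^1,\phi^2)$ and $\vartheta_x=2\arg(\phi^1_x+i\phi^2_x)$, and write $\langle F\rangle=Z^{-1}\EE[F\prod_x|\phi_x|^2]$. By Wick's formula, $\langle\cdot\rangle$ is a probability measure and
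\begin{equation}\label{spin}
G(X,q)=\Big\langle\prod_je^{iq_j\vartheta_{x_j}}\Big\rangle .
\end{equation}
The right side vanishes if $\sum_jq_j\ne0$. Wick's formula also gives, for symmetric $2\times2$ matrices $A_x$,
\begin{equation}\label{trace}
\Big\langle\prod_x\frac{\phi_x^{\mathsf T}A_x\phi_x}{|\phi_x|^2}\Big\rangle=\EE\prod_{\text{cycles }\cC}\frac12\operatorname{tr}\prod_{x\in\cC}A_x,
\end{equation}
where the inner product follows the order of the cycle. The matrix $\operatorname{diag}(1,-1)$ produces the factor $\cos\vartheta_x$, and the all-ones matrix produces $1+\sin\vartheta_x$. In particular $\PP(x\leftrightarrow y)=\langle\cos\vartheta_x\cos\vartheta_y\rangle=G/2$.

\subsection{Adding and removing sites}

Below, $S$ and $S'$ are multisets of $\Lambda$ with multiplicities at most $2$ and with labelled copies. Let $Z(S,S')=\per(P(a,b))_{a\in S,b\in S'}$ and $Z(S)=Z(S,S)$. Let $\PP_S$ be the model on $S$, and let $f_S(x)=Z(S-x)/Z(S)\le1$. For lists $A=(a_i)$ and $B=(b_i)$ of distinct elements, \eqref{MN} gives
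\begin{equation}\label{minor}
\frac{\PP_S(\sigma(a_i)=b_i\ \forall i)}{\prod_iP(a_i,b_i)}=\frac{Z(S-A,S-B)}{Z(S)}\le\frac{\sqrt{Z(S-A)Z(S-B)}}{Z(S)}.
\end{equation}
A new element $x$ is either fixed or inserted into a jump, so
\begin{equation}\label{insert}
\frac{Z(S+x)}{Z(S)}=1+\sum_{a\in S}\EE_S\frac{P(a,x)P(x,\sigma(a))}{P(a,\sigma(a))}.
\end{equation}
We partition $\Lambda$ into rectangles, called \emph{blocks}, with sides between $\lceil W\rceil$ and $2\lceil W\rceil$. Let $k_S(x)$ be the number of elements of $S$ in the block of $x$.

\begin{lemma}\label{crude}
We have $f_S(x)\le C\mu/k_S(x)^2$ and $Z(S+x)\le C\mu Z(S)$. If $S$ has at least $W^2/2$ elements in every block that meets $A\subseteq S$, then $Z(S-A)\le(C/\mu)^{|A|}Z(S)$.
\end{lemma}

\begin{proof}
Let $Q$ be the maximum of $1$ and of $k_S(x)^2f_S(x)/\mu$ over all $S$ and $x\in S$. By \eqref{minor}, $\PP_S(\sigma(a)=b)\le P(a,b)Q\mu/(k_S(a)k_S(b))$. The sum of $1/k_S(b)$ over a block is at most $1$. Hence
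\[
\PP_S(|\sigma(a)-a|\ge tW)\le \frac{Ce^{-t^2/2}Q\mu}{k_S(a)},\qquad \EE_S|\sigma(a)-a|\le CW\sqrt{\log\frac{CQ\mu}{k_S(a)}}.
\]
Let $x\in S$ and $k=k_S(x)\ge2$. Apply \eqref{insert} to $S-x$, and keep the $k-1$ terms with $a$ in the block of $x$. In these terms the ratio is at least $\exp(-C-C|\sigma(a)-a|/W)$. Jensen's inequality gives
\[
1/f_S(x)\ge(k-1)e^{-C-C\sqrt{\log(CQ\mu/k)}}\ge ck\sqrt{k/(Q\mu)}.
\]
The final bound also holds for $k=1$. As $k\le C\mu$, we get $Q\le C\sqrt Q$, so $Q\le C$.

It follows that the sum of $f_S(a)^{1/2}$ over a block is at most $C\sqrt\mu$. By \eqref{minor} and \eqref{insert},
\[
Z(S+x)/Z(S)\le1+\Big(\sum_aP(a,x)f_S(a)^{1/2}\Big)^2\le C\mu.
\]
For the last claim, remove the elements of $A$ one at a time and use $N!/(N-j)!\ge(N/e)^j$ in each block.
\end{proof}

Away from the boundary the constant can be made sharp, whatever $S$ looks like at a large distance.

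\begin{lemma}\label{sharp}
For every $\epsilon>0$ there is $L$ with the following property. If $W\ge L$, $\dist(x,\ZZ^2\setminus\Lambda)\ge LW$, and $S$ differs from $\Lambda$ at no more than $W$ sites within distance $LW$ of $x$, then
\[
\Big|\frac{Z(S+x)}{\mu Z(S)}-1\Big|\le\epsilon.
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $L,W\to\infty$. Measure lengths in units of $W$, with the origin at $x$. For $\sigma$ drawn from $\PP_S$, consider the measure
\[
\nu=\mu W^{-4}\sum_{a\in S}P(a,\sigma(a))^{-1}\delta_{(a,\sigma(a))}
\]
on $\RR^2\times\RR^2$. By \eqref{minor}, its $j$th factorial moment measure is symmetric in the $j$ targets. By Lemma \ref{crude}, on compact sets it gives mass at most $C^jW^{-4j}$ to each tuple. Along a subsequence, $\nu$ therefore converges vaguely in law, together with its moments. The $j$th moment of the limit is at most $C^j$ times Lebesgue measure, so almost surely the limit has a density $g\le C$.

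The symmetry for $j=4$ shows that, for rectangles $A,A',B,B'$, the limit of
\[
\nu(A\times B)\nu(A'\times B')-\nu(A\times B')\nu(A'\times B)
\]
has second moment zero. Hence $g(a,b)=g_1(a)g_2(b)$. Exactly one jump starts and one jump ends at each element of $S$, and long jumps are negligible by \eqref{minor} and Lemma \ref{crude}. With $\gamma(z)=e^{-|z|^2}/\pi$, we obtain
\[
g_1\cdot(\gamma*g_2)=1,\qquad g_2\cdot(\gamma*g_1)=1 .
\]
The functions $g_1,g_2$ are bounded, so they are also bounded away from $0$ and Lipschitz.

Fix $h\in\RR^2$, and let $r(a)=g_1(a+h)/g_1(a)$ and $r^*=\sup r$. The two equations express $r(a)$ as a harmonic mean of arithmetic means of $r$. Thus $r(a)$ is at most an average of $r$ under a kernel that is bounded below by a positive multiple of $\gamma*\gamma(a-\cdot)$. If $r(a_j)\to r^*$, it follows that $r(a_j+\cdot)\to r^*$ locally uniformly. Then $g_1(a_j+Nh)/g_1(a_j)\to(r^*)^N$ for every $N$, which forces $r^*\le1$. Since $h$ is arbitrary, $g_1$ is constant and $g\equiv1$.

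Finally, by \eqref{insert},
\[
\frac{Z(S+x)}{\mu Z(S)}=\frac1\mu+\frac1{\pi^2}\EE_S\int e^{-|a|^2-|b|^2}d\nu .
\]
The tails of the integral are controlled by Lemma \ref{crude}, so the right side tends to $1$. This is a contradiction.
\end{proof}

\section{Proof of the upper bound in Theorem \ref{T3}}\label{S3}

In this section, lengths are measured in units of $W$ unless stated otherwise, so that $P(x,y)=e^{-|x-y|^2}$.

\subsection{A preliminary proposition}

\begin{proposition}\label{P:up}
Let $(X,q)$ be a charge configuration of any size. Suppose that $Z(S-U)\le A(C_0/\mu)^{|U|}Z$ for $S\in\{I,J\}$ and all $U\subseteq S$. Let $L\ge1$ and $d(z)=L+\dist(z,X)$. Let $a\in C^3(\RR^2)$ satisfy $|\nabla^ja|\le C_0\beta d^{-j}$ for $j=1,2,3$. Then, with $C$ depending only on $C_0$,
\[
\log G(X,q)\le\log A-2\sum_jq_ja(x_j)+\frac1{4\beta}\int|\nabla a|^2+\frac{C|X|}L .
\]
\end{proposition}

\begin{proof}
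Define the following functions in $L^2(\RR^2)$:
\[
v_x(z)=\tfrac2{\sqrt\pi}e^{-2|z-x|^2},\qquad u_y=v_y\,e^{h_y-|\nabla a|^2/2},
\]
where $h_y(z)=2\nabla a(z)\cdot(z-y)-\frac14\Delta a(z)$. The product $v_xv_y$ is $P(x,y)$ times the density of $z=(x+y)/2+\xi$, where $\xi$ is centered Gaussian with covariance $\frac18\mathrm{Id}$. Gaussian integration by parts gives $\EE h_y(z)=(x-y)\cdot\EE\nabla a(z)$, and hence $\EE[h_x(z)+h_y(z)]=0$.

Put $b=\nabla a(y)$. Since $d$ is $1$-Lipschitz, Taylor's formula gives the following identities, up to errors of at most $C\beta d(y)^{-3}e^{C|x-y|}$:
\[
\EE h_y=a(x)-a(y),\qquad \EE h_y^2=(b\cdot(x-y))^2+\tfrac12|b|^2,\qquad \EE(h_x+h_y)^2=2|b|^2 .
\]
Terms of higher order in the exponentials obey the same error bound. Thus, with $M(x,y)=P(x,y)\exp(a(x)-a(y)-|\nabla a(y)|^2/4)$,
\[
M(x,y)=\langle v_x,u_y\rangle+E(x,y),\qquad\langle u_x,u_y\rangle=P(x,y)+E'(x,y),
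\]
where $|E|+|E'|\le C\beta d(y)^{-3}e^{-|x-y|^2/2}$. The lattice has density $1/\beta$, so
\[
\sum_{x,y}(|E|+|E'|)\le C\mu|X|/L.
\]

Expand the permanent of $P+E'$ on $J-V$ in the entries of $E'$. By \eqref{minor} and the hypothesis, it is at most $A(C_0/\mu)^{|V|}Ze^{C|X|/L}$. Next expand $\per M_{I\times J}$ in the entries of $E$, and apply \eqref{MN} to the complementary minors of $(\langle v_x,u_y\rangle)$. This gives $\per M_{I\times J}\le AZe^{C|X|/L}$. On the other hand,
\[
\per M_{I\times J}=Z\,G(X,q)\exp\Big(2\sum_jq_ja(x_j)-\frac14\sum_{y\in J}|\nabla a(y)|^2\Big).
\]
The last sum is at most $\beta^{-1}\int|\nabla a|^2+C|X|/L$, which completes the proof.
\end{proof}

\subsection{Proof of the upper bound}

Here constants may depend on $k$. Choose $L_1$ large depending on $k$ and $\epsilon$, and then $L$ much larger. Starting from $\Lambda$, add and remove the charged sites by Lemma \ref{sharp}, and then remove $U$ by Lemma \ref{crude}. There are as many additions as removals, so the hypothesis of Proposition \ref{P:up} holds with $\log A=\epsilon/3$. Take
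\[
a(z)=-\frac\beta\pi\sum_jq_j\log(L_1^2+|z-x_j|^2).
\]
Then $-\Delta a/(4\beta)=\sum_jq_j\varphi(\cdot-x_j)$ for the probability density $\varphi(z)=L_1^2/(\pi(L_1^2+|z|^2)^2)$. Also $|a(z)-a(x_j)|\le C\beta\log(2+|z-x_j|/L_1)$. Integration by parts gives
\[
\frac1{4\beta}\int|\nabla a|^2=\sum_jq_ja(x_j)+O(\beta).
\]
Since $\sum_jq_j=0$, we have $\sum_jq_ja(x_j)=\cE+O(\beta\log(L_1W))$, where $\cE$ is computed in lattice units. As $\beta\log W\to0$, Proposition \ref{P:up} yields $\log G\le-\cE+\epsilon$. \qed

\section{Proof of the lower bound in Theorem \ref{T3}}\label{S4}

It suffices to prove, for small $\epsilon$, that
\begin{equation}\label{goal}
\log G(X,q)\ge-\cE(X,q)-20k^2\epsilon(1+\beta\log R).
\end{equation}
We choose, in this order, a small $\delta$, a large integer $H$, a large $r_0$, a small $\epsilon_1$, and $L$. Thus $W$ and $R/W$ are large compared with all other parameters. In this section constants may depend on $k,\epsilon,\delta,H$, but not on the later parameters.

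\subsection{Reduction to an integer flow}

Let $M=\lfloor\delta W\rfloor$, $m=M^2$, and $R'=R/M$. For $u\in\ZZ^2$, define the \emph{cell} $\Delta_u=Mu+\{0,\dots,M-1\}^2$. Let $\cD$ be the rectangle of those $u$ for which $\Delta_u$ is at distance at least $\epsilon R/10$ from $\ZZ^2\setminus D$.

We form a bipartite graph with vertices $u^\pm=u\pm(\frac14,\frac14)$, $u\in\cD$, called \emph{hubs}. It has an edge $e=(u,v)$ directed from $u^+$ to $v^-$ whenever $|u-v|_\infty\le H$. Let $\kappa_e$ be the minimum of $P$ on $\Delta_u\times\Delta_v$, and let $\bar N_e=m^2\kappa_e/\mu\asymp m$. Independently colour each jump $x\to y$ from $\Delta_u$ to $\Delta_v$ \emph{red} with probability $\kappa_e/P(x,y)$. All other jumps are \emph{blue}. Let $N_e$ be the number of red jumps from $\Delta_u$ to $\Delta_v$.

Let $\Omega_0$ be the event that all jumps starting or ending in $X$ are red. By \eqref{minor} and Lemma \ref{crude}, $\PP(\sigma(x)=y)\le CP(x,y)/\mu$ with $C$ absolute. Comparing sums with Gaussian integrals, we can choose $\delta$ and $H$ so that, for large $W$,
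\begin{equation}\label{choice}
\PP(\Omega_0)\ge1-\epsilon,\qquad \Sigma:=\sum_{|v|_\infty\le H}\bar N_{(0,v)}v_1^2\ge\frac{1-\epsilon}{2\beta}.
\end{equation}
Call $u\in\cD$ \emph{unbalanced} if $|N_e-\bar N_e|>\epsilon_1\bar N_e/2$ for some $e=(u,v)$.

\begin{proposition}\label{P:bal}
Let $\epsilon_2>0$. If $L$ is large enough, then for every $S\subseteq\cD$, all elements of $S$ are unbalanced with probability at most $\epsilon_2^{|S|}$.
\end{proposition}

\begin{proof}
Sort the $m$ jumps from $\Delta_u$ into types: red to a given cell, or blue. Define the \emph{nominal count} of a type as $\mu^{-1}$ times the total weight of all possible jumps of that type. A red jump has weight $\kappa_e$, and a blue jump has the remaining weight. The nominal counts add up to $(1+o(1))m$. So if $u$ is unbalanced, some type exceeds its nominal count by $c_1m$, where $c_1>0$ depends on $\epsilon_1,\delta,H$.

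Fix a type for each $u\in S$, and an integer $j$. The joint factorial moment, of order $j$ in each of these counts, is a sum of the minors in \eqref{minor}. To bound a minor, remove the sources by Lemma \ref{sharp}. For the targets, first use Lemma \ref{sharp} for those within distance $AW$ of their sources, and then Lemma \ref{crude} for the others. Lemma \ref{sharp} applies because each relevant ball loses a bounded number of sites. For a small enough error in that lemma and a large enough $A$, neither depending on $j$, the moment is at most $\prod_{u\in S}(\bar N(u)+c_1m/2)^j$. Here $\bar N(u)\le2m$ is the nominal count of the chosen type.

By Markov's inequality and a union bound over the types, the probability is at most $(C(1-c_2)^j)^{|S|}$, with $c_2>0$ independent of $j$. Now take $j$ large.
\end{proof}

Condition on the set $\mathcal B$ of blue jumps. Let $a_u$ and $b_u$ be the numbers of sites of $\Delta_u$ at which no blue jump starts and ends, respectively. Let $Q_u$ be the total charge in $\Delta_u$. For $j\in\ZZ$, let $\mathcal N_j$ be the set of integer vectors $N$ with
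\[
\sum_vN_{(u,v)}=a_u+jQ_u,\qquad\sum_uN_{(u,v)}=b_v-jQ_v .
\]
Put $Z_j=\sum_{N\in\mathcal N_j}\prod_e\bar N_e^{N_e}/N_e!$, where $1/N_e!=0$ if $N_e<0$.

Exactly $\prod_ua_u!\,b_u!/\prod_eN_e!$ systems of red jumps have counts $N\in\mathcal N_0$. Moreover, $\sum_eN_e$ is the same on all the sets $\mathcal N_j$. So the conditional law of $N$ is given by the terms of $Z_0$. On $\Omega_0$ we may instead complete $\mathcal B$ by red jumps to a bijection from $I$ to $J$, or from $J$ to $I$. As $Z(I,J)=Z(J,I)$, this gives
\begin{equation}\label{reduce}
G\ge\EE\Big[1_{\Omega_0}\alpha_\pm\frac{Z_{\pm1}}{Z_0}\Big],\qquad\alpha_\pm=\prod_u\frac{(a_u\pm Q_u)!\,(b_u\mp Q_u)!}{a_u!\,b_u!}.
\end{equation}
Log-convexity of the factorial implies $\alpha_+\alpha_-\ge1$.

\subsection{Auxiliary variables}

A \emph{flow} is a real function on the edges. Its divergence at a hub is outflow minus inflow. Let $\mathbf Q$ equal $Q_u$ at both hubs $u^\pm$. An integer flow with divergence $i\mathbf Q$ translates $\mathcal N_j$ to $\mathcal N_{j+i}$.

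The edges $(u,u)$, $(u,u+e_1)$, and $(u,u+e_2)$ form the \emph{backbone}. It is part of a planar hexagonal lattice, whose \emph{faces} we identify with their centers $\ZZ^2+(\frac12,\frac12)$. A face is \emph{inner} if all six of its edges are in our graph, and \emph{outer} otherwise. For a function $g$ on the faces, let $\partial g(e)$ be its value on the left of the backbone edge $e$ minus its value on the right. If $g$ is real and vanishes on outer faces, then $\partial g$ is a flow with zero divergence.

Close each edge $e$ outside the backbone by a simple backbone path, chosen in a translation invariant way. This gives a flow $c_e$ with values in $\{0,\pm1\}$, zero divergence, and $c_e(e)=1$. The \emph{basic cycles} are the flows $\partial1_f$ for inner faces $f$, and those $c_e$ that are contained in our graph.

Let $K=m^{3/5}$, and let $\chi$ be the probability density proportional to $(1-t^2/K^2)_+^{2000}$. Take independent variables $\theta_c$ uniform on $[0,1)$, one for each basic cycle, and $\xi_e$ with density $\chi$, one for each edge. Define
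\[
\eta=N+\sum_c\theta_cc,\qquad F=\eta-\xi,\qquad Y_e=(1-|\xi_e|/K)^{-1}.
\]
Then $|\eta_e-N_e|\le C$. The $Y_e$ are independent, and have a fixed law with finite moments up to order $2000$.

Given $\mathcal B$ and $F$, let $\nu$ be the measure on triples $(j,N,\theta)$, $N\in\mathcal N_j$, with density
\[
\prod_e\chi(\eta_e-F_e)\,\bar N_e^{N_e}/N_e! .
\]
Its normalized restriction to $\{j=0\}$ is the conditional law of $(N,\theta)$. Also $\int\nu(j=i)\,dF=Z_i$.

Call $e$ \emph{regular} if $|F_e-\bar N_e|\le\epsilon_1\bar N_e$. Let $w_e(t)=\chi(t-F_e)\bar N_e^t/\Gamma(t+1)$ if $e$ is regular, and $w_e(t)=\chi(t-F_e)$ otherwise. These functions are log-concave. For regular $e$ and $|t|Y_e\le K/2$, the bound $(\log\Gamma)''(x+1)\le1/x$ gives
\begin{equation}\label{hess}
\log\frac{w_e(\eta_e+t)\,w_e(\eta_e-t)}{w_e(\eta_e)^2}\ge-t^2\Big(\frac{1+2\epsilon_1}{\bar N_e}+\frac{CY_e^2}{K^2}\Big).
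\end{equation}

Write the factor of $e$ in the density of $\nu$ as $w_e(\eta_e)\gamma_e(N_e,\eta_e)$. If $e$ is regular, then $|\gamma_e-1|\le\epsilon_3:=C\epsilon_1$ wherever $w_e>0$. \emph{Mark} each regular edge independently with probability $1-(1-\epsilon_3)/\gamma_e\le2\epsilon_3$, and mark all other edges. This splits $\nu$ according to the set of marked edges. Each summand has the form $\prod_ew_e(\eta_e)\cdot\rho$, where the density of $\rho$ depends only on the pairs $(N_e,\eta_e)$ with $e$ marked.

Let $\cX_0$ consist of the outer faces and the faces adjacent to a marked backbone edge. The source cell of an edge that is not regular is unbalanced. By Proposition \ref{P:bal}, we can therefore choose $\epsilon_1$ and $L$ so that each edge is marked with probability at most $1/r_0$, and
\begin{equation}\label{base}
\PP(S\subseteq\cX_0)\le r_0^{-30|S|}
\end{equation}
for every set $S$ of inner faces with mutual distances greater than $3r_0$.

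\subsection{Releasing the constraints}

Fix $\mathcal B$, $F$, and the marks. The next definition records which real flows may be added to $\eta$.

\begin{definition}
A \emph{frame} $(\cP,\cX)$ consists of a partition $\cP$ of the faces and a set $\cX$ of \emph{pinned} faces that contains the outer faces. A backbone edge is \emph{frozen} if its two faces lie in one class. All other edges are \emph{free}.

A pair $(\omega,i)$, $i\in\ZZ$, is \emph{admissible} if $\dv\omega=i\mathbf Q$ and $\omega=\omega'+\sum_et_ec_e$, where:
\begin{itemize}
\item the $t_e$ are real, and the sum runs over basic cycles $c_e$ with no marked or frozen edge;
\item $\omega'$ is a backbone flow that vanishes on frozen edges and on edges between two pinned faces;
\item $\omega'\equiv\partial a\pmod1$ for an $\RR/\ZZ$-valued function $a$ on the faces that is constant on classes and zero on $\cX$.
\end{itemize}
Let $w$ be the product of $w_e(\eta_e)$ over the free edges. A measure is \emph{adapted} to the frame if it equals $w\rho$, where
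\[
\int\Psi(\eta+\omega,j+i)\,d\rho=\int\Psi(\eta,j)\,d\rho
\]
for all admissible $(\omega,i)$ and all $\Psi\ge0$ that depend only on $j$ and the free coordinates of $\eta$.
\end{definition}

Let $\cP_0$ be the partition into singletons. The summand of $\nu$ with the given marks is adapted to $(\cP_0,\cX_0)$. Indeed, shift $\theta$ by $a$ and $(t_e)$ modulo $1$, and shift $N$ by the integer flow that makes $\eta$ increase by $\omega$. This preserves the product of counting and Lebesgue measure, and it fixes $(N_e,\eta_e)$ on marked edges.

The following proposition unpins a group of faces, apart from a small error.

\begin{proposition}\label{P:step}
Let $\nu'$ be adapted to $(\cP,\cX)$. Let $B$ be a union of classes of inner faces, with $\cY=\cX\cap B\neq\emptyset$. Let $g_1,\dots,g_p$ be real functions on the faces that are constant on classes and equal to $1$ on $\cY$. Assume that they vanish outside $B$ and on the neighbours of such faces, and that the flows $b_i=\partial g_i$ have disjoint supports. Let $\cP'$ be obtained by merging $B$ into one class. For every positive integer $A_0$, we can write $\nu'=\nu_{\rm s}+\nu_{\rm r}+\nu_{\rm x}$ so that:
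\begin{enumerate}
\item[(a)] $\nu_{\rm s}$ is adapted to $(\cP',\cX\setminus\cY)$, and $\nu_{\rm r},\nu_{\rm x}$ are adapted to $(\cP',\cX)$;
\item[(b)] $\nu_{\rm r}(j=0)\le(3/A_0)^p\,\nu'(j=0)$;
\item[(c)] $\nu_{\rm x}$ is carried by the set where, for some $i$,
\begin{equation}\label{bad}
w(\eta+A_0b_i)\,w(\eta-A_0b_i)<w(\eta)^2/2 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\nu'=w\rho$. Each $(b_i,0)$ is admissible, since $g_i$ is an integer on $\cX$. Let $\mathsf w_i$ be the product of the $w_e$ over the support of $b_i$, and define
\[
\psi_i(\eta)=\int_0^1\min\{\mathsf w_i(\eta+tb_i),\mathsf w_i(\eta+(t-1)b_i)\}\,dt .
\]
Log-concavity gives
\begin{equation}\label{psi}
\min\{\mathsf w_i(\eta+b_i),\mathsf w_i(\eta-b_i)\}\le\psi_i(\eta)\le\mathsf w_i(\eta).
\end{equation}
Moreover, $\sum_{l\in\ZZ}\psi_i(\eta+(l+\alpha)b_i)$ does not depend on $\alpha\in\RR$, because it is the integral of the same minimum over $t\in\RR$.

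Inside $w$, we substitute
\[
\prod_i\mathsf w_i=\sum_i\psi_i\prod_{h<i}(\mathsf w_h-\psi_h)\prod_{h>i}\mathsf w_h+\prod_i(\mathsf w_i-\psi_i).
\]
The sum over $i$ defines $\nu_{\rm s}$. The last product defines $\nu_{\rm x}$ on the set in (c), and $\nu_{\rm r}$ elsewhere.

\emph{Proof of (a).} A pair that is admissible for $(\cP',\cX)$ is admissible for $(\cP,\cX)$, and vanishes on the newly frozen edges. The factors that move from $w$ into $\rho$ depend only on those edges. So $\nu_{\rm r}$ and $\nu_{\rm x}$ are adapted.

Each term of $\nu_{\rm s}$ has the form $w'\psi_i\Xi\rho$. Here $w'$ is the product over the edges that remain free, and $\Xi$ depends only on newly frozen edges outside the support of $b_i$. Let $(\omega,i')$ be admissible for $(\cP',\cX\setminus\cY)$, and let $\alpha\in\RR$ represent the value of $a$ on $B$. Then $a-\alpha g_i$ vanishes on $\cX$, and $(\omega-\alpha b_i,i')$ is admissible for $(\cP,\cX)$. For a test function $\Psi$ of the new frame, we obtain
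\[
\int\Psi(\eta+\omega,j+i')\,\psi_i(\eta)\,\Xi\,d\rho=\int\Psi(\eta,j)\,\psi_i(\eta+\alpha b_i)\,\Xi\,d\rho .
\]
Pick $e$ with $b_i(e)\ne0$. The translates of the slab $\{0\le\eta_e/b_i(e)<1\}$ by $\ZZ b_i$ tile the space. By invariance, the right side equals the integral over this slab of $\Psi\,\Xi\sum_l\psi_i(\eta+(l+\alpha)b_i)$. It is therefore unchanged if we replace $\alpha$ by $0$, as required.

\emph{Proof of (b).} Fix $i$ and $\eta$, and let $z_l=\mathsf w_i(\eta+lb_i)$ for $l\in\ZZ$. This sequence is unimodal. Call $l$ good if $z_{l+A_0}z_{l-A_0}\ge z_l^2/2$. If $l$ is good, then $A_0$ consecutive terms are at least $z_l/\sqrt2$, so $z_l\le(\sqrt2/A_0)\sum_hz_h$. By \eqref{psi} and telescoping on either side of the mode,
\begin{align*}
\sum_{l\text{ good}}(\mathsf w_i-\psi_i)(\eta+lb_i)&\le\sum_{l\text{ good}}\big[(z_l-z_{l+1})_++(z_l-z_{l-1})_+\big]\\
&\le2\max_{l\text{ good}}z_l\le\frac3{A_0}\sum_hz_h .
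\end{align*}
Now write both sides of (b) as integrals over the intersection of $p$ slabs, one for each $b_i$. The sums over translates factorize, because the supports are disjoint. This proves (b).
\end{proof}

We apply Proposition \ref{P:step} on a sequence of scales. Let $r_{l+1}=r_l^{3/2}$ and $\bar r_l=r_l^{5/4}$. Let $l_*$ be the first $l$ with $r_l\ge\sqrt{R'}$, so that $r_{l_*}\le R'^{3/4}$. For $l\le l_*$ we construct a frame $(\cP_l,\cX_l)$ and a $2$-Lipschitz map $\Phi_l:\RR^2\to\RR^2$. The map moves points by at most $r_l/4$, and two faces are in the same class exactly when they have the same image. We start from the identity map.

Call $z\in\cX_l$ \emph{isolated} if no face of $\cX_l$ is at a distance in $(3r_l,r_{l+1}]$ from $z$. Its \emph{cluster} consists of the faces of $\cX_l$ within distance $3r_l$. Two isolated faces either have the same cluster or are more than $r_{l+1}$ apart. Choose one isolated face as the center of each cluster.

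For each center $z$ in turn, put $t(f)=|\Phi_l(f)-\Phi_l(z)|$ and apply Proposition \ref{P:step} with
\[
B=\{f:t(f)\le\bar r_l\},\qquad p=\lfloor\tfrac18\log r_l\rfloor,\qquad g_i(f)=\min\{1,(2-t(f)/\rho_i)_+\},
\]
where $\rho_i=4^ir_l$. Since $\rho_p\le\bar r_l/3$, the hypotheses hold with $\cY$ equal to the cluster. We fix an absolute constant $A_0$ such that $(3/A_0)^p\le r_l^{-500}$. Splitting a measure into three summands amounts to drawing a random outcome ${\rm s}$, ${\rm r}$, or ${\rm x}$. The set $\cX_{l+1}$ is obtained from $\cX_l$ by deleting the clusters with outcome ${\rm s}$.

Let $\Phi_{l+1}$ be $\Phi_l$ followed by a radial collapse around each point $\Phi_l(z)$. The collapse replaces a radius $t\le r_{l+1}/4$ by
\[
(t-\bar r_l)_+/(1-4\bar r_l/r_{l+1}),
\]
and is the identity elsewhere. These discs are disjoint. The collapse moves points by at most $\bar r_l$, has Lipschitz constant $(1-4r_l^{-1/4})^{-1}$, and merges exactly the sets $B$. For large $r_0$ the required properties thus persist. Only points within distance $r_{l+1}/2$ of $\cX_l$ are moved at this step.

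A marked backbone edge is always frozen or between two pinned faces. Hence admissible flows vanish on marked edges.

\begin{proposition}\label{P:sparse}
Let $l\le l_*$. Let $S$ be a set of faces with mutual distances greater than $3r_l$ and at distance at least $2r_l$ from the outer faces. Then $\PP(S\subseteq\cX_l)\le r_l^{-30|S|}$.
\end{proposition}

\begin{proof}
The case $l=0$ is \eqref{base}. Assume the claim for $l$, and let $S$ be as in the statement for $l+1$. If $S\subseteq\cX_{l+1}$, then each $z\in S$ lies in $\cX_l$ and is of one of three kinds.

\emph{Kind 1: $z$ is not isolated.} Then there is $z'\in\cX_l$ with $3r_l<|z-z'|\le r_{l+1}$. The induction hypothesis applies to the union of these pairs. So $h$ given elements are all of this kind with probability at most $(Cr_{l+1}^2r_l^{-60})^h=(Cr_l^{-57})^h$.

\emph{Kind 2: $z$ is isolated, with outcome ${\rm r}$.} Distinct elements of $S$ have distinct clusters. By Proposition \ref{P:step}(b), applied successively, $h$ given elements are all of this kind with probability at most $r_l^{-500h}$.

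\emph{Kind 3: $z$ is isolated, with outcome ${\rm x}$.} The flow $b_i$ is bounded by $3/\rho_i$, and is supported on regular edges within distance $3\rho_i$ of the center. Suppose that the average of $Y_e^2$ over the backbone edges in this ball is at most $2\EE Y_e^2$. Then $\sum_eb_i(e)^2Y_e^2\le C$, and for large $W$, \eqref{hess} excludes \eqref{bad}. So one of these averages is larger, for some $i$ and some center within distance $3r_l$ of $z$. By Rosenthal's inequality of order $800$ and a union bound, this has probability at most $r_l^{-500}$. These events are independent for distinct $z\in S$.

At least $0.8|S|$ elements are of kind 1, or at least $0.1|S|$ are of one of the other kinds. For large $r_0$ we conclude that
\[
\PP(S\subseteq\cX_{l+1})\le2^{|S|}\big[(Cr_l^{-57})^{0.8|S|}+2r_l^{-50|S|}\big]\le r_l^{-45|S|}=r_{l+1}^{-30|S|}.\qedhere
\]
\end{proof}

\subsection{Proof of the lower bound}

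Let $\Phi=\Phi_{l_*}$. Let $u_j$ be the index of the cell containing $x_j$, and call $u_j^\pm$ the charged hubs. Let $d(z)$ be $1$ plus the distance from $z$ to the charged hubs. Let $\Omega_1$ be the event that
\begin{itemize}
\item every face of $\cX_{l_*}$ is within distance $\epsilon R'/4$ of an outer face, and
\item for each $l<l_*$, no face of $\cX_l$ is within distance $2r_{l+1}$ of a charged hub.
\end{itemize}
By Proposition \ref{P:sparse},
\[
\PP(\Omega_1^c)\le CR'^2r_{l_*}^{-30}+C\sum_lr_l^{-27}\le\epsilon.
\]
On $\Omega_1$, the map $\Phi$ fixes all points within distance $r_1$ of a charged hub, and moves every point $z$ by at most $d(z)/10$.

\paragraph{Step 1: an admissible flow.}
Consider the function
\[
\frac1{2\pi}\sum_jq_j\big[\arg(z-u_j^+)+\arg(z-u_j^-)\big]\pmod1 .
\]
As $\sum_jq_j=0$, it has a bounded real branch outside the convex hull of the charged hubs. Multiply this branch by a smooth cutoff to obtain a function $a$ that vanishes within distance $\epsilon R'/2$ of the outer faces. Let $\mathbf J=(\partial_2a,-\partial_1a)$. At distance at least $1/8$ from the charged hubs, $|\mathbf J|\le C/d$ and $|\nabla\mathbf J|\le C/d^2$. The cutoff changes the Dirichlet energy by $O(1)$. The usual formula for the energy of neutral charges in the plane gives
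\begin{equation}\label{coulomb}
\sum_{u}|\mathbf J(u)|^2=-\frac2\pi\sum_{i,j}q_iq_j\log(1+|u_i-u_j|)+O(1)=\frac{\cE}\beta+O(\log W).
\end{equation}

Assume $\Omega_1$. For a backbone edge with right face $f$ and left face $f'$, let $\omega'(e)$ be the integral of $da$ along the segment from $\Phi(f)$ to $\Phi(f')$. Then $\omega'\equiv\partial(a\circ\Phi)\pmod1$, and $\omega'$ vanishes on frozen edges. Both $a\circ\Phi$ and $\omega'$ vanish on and between pinned faces. By the bound on the displacement of $\Phi$, these segments can be deformed linearly into the edges of the dual lattice without meeting a charged hub. Hence $\dv\omega'=\mathbf Q$ and $|\omega'|\le C/d$.

For $e=(u,v)$, put $t_e=\bar N_e\,(v-u)\cdot\mathbf J(u)/\Sigma$. Let $\omega=\omega'+\sum_et_ec_e$, where the sum runs over the basic cycles $c_e$ with no marked or frozen edge. Then $(\omega,1)$ and $(-\omega,-1)$ are admissible for the final frame, and $|\omega_e|\le C/d(u)$. The flow $\omega$ is determined by the marks and the outcomes.

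\paragraph{Step 2: the energy of the flow.}
Suppose for a moment that $\mathbf J$ is constant, that $\Phi$ is the identity, and that no cycle is omitted. Then $\omega$ and $(t_e)$ are translation invariant flows with zero divergence that agree off the backbone. Both satisfy $\sum_v\omega_{(u,v)}(v-u)=\mathbf J$, by the symmetry of $\bar N$ and the definition of $\Sigma$. The backbone has three edges per cell, so these facts force $\omega_e=t_e$ on the backbone too.

Call $u$ \emph{disturbed} if a marked edge or a point moved by $\Phi$ lies within distance $C$ of it, where $C$ is large compared with the diameters of the basic cycles. If $u$ is not disturbed and $d(u)\ge C$, the preceding paragraph gives $\omega_e=t_e+O(d(u)^{-2})$ for $e=(u,v)$. Since $\sum_vt_{(u,v)}^2/\bar N_{(u,v)}=|\mathbf J(u)|^2/\Sigma$, we obtain
\[
\sum_e\frac{\omega_e^2}{\bar N_e}\le\frac1\Sigma\sum_u|\mathbf J(u)|^2+C\beta+C\beta\sum_{u\text{ disturbed}}d(u)^{-2}.
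\]
Only $u$ at distance at least $\epsilon R'/3$ from the outer faces contribute. By Proposition \ref{P:sparse}, each of these is disturbed with probability at most $C/r_0$. So the last term has mean at most $(C/r_0)\beta\log R$.

Next, for $e=(u,v)$ write $d_e=d(u)$. Then $\EE\sum_eY_e^2/(Kd_e)^2\le CK^{-2}\log R$, and $K^{-2}=o(\beta)$. The probability that $Y_e>cKd_e$ for some $e$ tends to $0$ as $W\to\infty$.

We combine these bounds with \eqref{choice}, \eqref{hess}, \eqref{coulomb}, and Markov's inequality, using $|\cE|\le k^2\beta\log R$. For large $r_0$ and $L$, there is an event $\Omega_2\subseteq\Omega_0\cap\Omega_1$ of probability at least $1-5\epsilon$ on which
\begin{equation}\label{cost}
\frac12\log\frac{w(\eta+\omega)\,w(\eta-\omega)}{w(\eta)^2}\ge-\cE-8k^2\epsilon(1+\beta\log R).
\end{equation}

\paragraph{Step 3: conclusion.}
We have split $\nu$ into summands $w\rho$, indexed by the marks and the outcomes, and each is adapted to its final frame. For a summand on which $\Omega_1$ holds,
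\[
\int_{j=\pm1}w\,d\rho=\int_{j=0}w(\eta\pm\omega)\,d\rho\ge\int_{j=0}\frac{w(\eta\pm\omega)}{w(\eta)}\,w\,d\rho .
\]
Sum over these summands and integrate over $F$. This gives
\[
Z_{\pm1}/Z_0\ge\EE[1_{\Omega_1}w(\eta\pm\omega)/w(\eta)\mid\mathcal B].
\]
Insert this into \eqref{reduce} and average over the two signs. By the AM--GM inequality and $\alpha_+\alpha_-\ge1$,
\[
G\ge\EE\Big[1_{\Omega_2}\frac{\sqrt{w(\eta+\omega)\,w(\eta-\omega)}}{w(\eta)}\Big].
\]
Now \eqref{cost} implies \eqref{goal}, and Theorem \ref{T3} is proved. \qed

\section{Proof of Theorem \ref{T2}}\label{S5}

Let $\varrho=e^{-s}$. Let $(y,y')$ be a uniformly chosen ordered pair of horizontally adjacent sites of $B$. Let $z_1,z_2,\dots$ be uniform sites of $B$. All these are independent of each other and of $\sigma$. Any fixed number of them are distinct with probability $1-o(1)$. We show that $(y,y')$ sees distinct arcs of the cycles as two independent sites do, up to a factor $\varrho^2$. Exchanging the targets of $y$ and $y'$ then yields a split-merge invariance.

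\paragraph{Step 1: a concentration identity.}
For a function $\varepsilon$ on $\Lambda$, let $\mathsf u(\varepsilon)$ be its average over $B$, and let $\mathsf v(\varepsilon)$ be the average of $\varepsilon(y)\varepsilon(y')$. Put
\[
\mathsf F(\varepsilon)=\big(\mathsf v(\varepsilon)-\varrho^2\mathsf u(\varepsilon)^2-(1-\varrho^4)/2\big)^2 .
\]
Place charges on finitely many independent random sites and adjacent pairs, with total charge $Q_h$ on the $h$th of them and $\sum_hQ_h=0$. By Theorem \ref{T3} with $D=B$, the correlation \eqref{spin} tends in probability to $\exp(-s\sum_hQ_h^2)$. This is its value when $\vartheta$ equals $\Theta+\xi_h$ on the $h$th site or pair, where $\Theta$ is a uniform angle and the $\xi_h$ are independent $N(0,2s)$ variables. We have
\[
\EE[\cos(\Theta+\xi_h)\mid\Theta]=\varrho\cos\Theta,\qquad\EE[\cos^2(\Theta+\xi_h)\mid\Theta]=\varrho^4\cos^2\Theta+\frac{1-\varrho^4}2 .
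\]
Expanding the powers, we conclude that
\begin{equation}\label{conc}
\langle\mathsf F(\cos\vartheta)\rangle\to0,\qquad\langle\mathsf u(\cos\vartheta)^N\rangle\to\varrho^N\,\EE\cos^N\Theta .
\end{equation}

\paragraph{Step 2: arcs.}
Fix $N$, and cut the cycles at $z_1,\dots,z_N$. The arc $\alpha_i$ starts at $z_i$ and stops just before the next cut point, which we denote by $z_{\tau_N(i)}$. This defines a permutation $\tau_N$ of $[N]$. Give independent uniform signs to the arcs and to the uncut cycles, and let $\varepsilon(x)$ be the sign at $x$.

Apply \eqref{trace} with the all-ones matrix at the cut points and $\operatorname{diag}(1,-1)$ at the sites of each monomial of $\mathsf F$. If $N'$ is the number of cycles of $\tau_N$, we get
\[
\EE[2^{N-N'}\mathsf F(\varepsilon)]=\EE\Big\langle\mathsf F(\cos\vartheta)\prod_{i\le N}(1+\sin\vartheta_{z_i})\Big\rangle+o(1).
\]
The right side is at most $2^N\langle\mathsf F(\cos\vartheta)\rangle+o(1)$. Since $\mathsf F\ge0$, \eqref{conc} gives $\EE\mathsf F(\varepsilon)\to0$.

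Given $\sigma$ and the cut points, $\mathsf v-\varrho^2\mathsf u^2$ is a quadratic form in the signs. Its variance is twice the sum of the squares of its off-diagonal coefficients. For $i\ne j$, it follows that
\begin{equation}\label{contact}
\PP(y\in\alpha_i,\,y'\in\alpha_j\mid\sigma,z_1,\dots,z_N)-\varrho^2\frac{|\alpha_i\cap B|\,|\alpha_j\cap B|}{|B|^2}\to0\quad\text{in }L^2 .
\end{equation}

\paragraph{Step 3: split-merge invariance.}
Pass to a subsequence along which $(p_i)$ converges in law to some $(P_i)$, and $\PP(\tau_N=\tau)$ converges to a limit $\varphi(\tau)$ for all $N$ and $\tau$. By exchangeability, $\varphi(\tau)$ depends only on the cycle type of $\tau$.

Define $\tau'$ like $\tau_{N+2}$, but with $(y,y')$ in place of $(z_{N+1},z_{N+2})$. Let $\tau$ be a permutation of $[N+2]$ in which $N+1$ and $N+2$ both have their preimages in $[N]$. By \eqref{contact}, $\PP(\tau'=\tau)\to\varrho^2\varphi(\tau)$. The same holds for $\tau$ composed on the right with the transposition of $N+1$ and $N+2$.

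Exchanging $\sigma(y)$ and $\sigma(y')$ composes $\tau'$ with this transposition. It changes the logarithm of the weight of $\sigma$ by at most $2\beta|\sigma(y)-\sigma(y')|$, which has mean $O(\beta W)=o(1)$ by Lemma \ref{crude}. So the two limits are equal. In particular, $\varphi$ does not change when two cycles of length at least $2$ are merged. Hence $\varphi$ takes a single value $c_N$ on the permutations of $[N]$ without fixed points.

\paragraph{Step 4: identification of the limit.}
Let $k_1,\dots,k_r\ge2$ have sum $N$. Computing the probability of a given partition of $z_1,\dots,z_N$ into cycles, we find
\begin{equation}\label{moments}
\EE\sum_{i_1,\dots,i_r\text{ distinct}}P_{i_1}^{k_1}\cdots P_{i_r}^{k_r}=c_N\prod_j(k_j-1)! .
\end{equation}
Here we used that these sums are continuous on the compact set of decreasing nonnegative sequences with sum at most $1$. Together with the constants, they span the algebra generated by the power sums of order at least $2$, which separates points. So the moments \eqref{moments} determine the law of $(P_i)$. For $\varrho$ times $\mathrm{PD}(1)$ they hold with $c_N=\varrho^N/N!$.

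Let $N$ be even. By \eqref{trace}, $\langle\mathsf u(\cos\vartheta)^N\rangle$ is, up to $o(1)$, the probability that all cycles of $\tau_N$ have even length. There are $((N-1)!!)^2$ such permutations. Thus \eqref{conc} gives
\[
c_N((N-1)!!)^2=\varrho^N\frac{(N-1)!!}{N!!},
\]
that is, $c_N=\varrho^N/N!$. The finite measure $\EE\sum_iP_i^2\delta_{P_i}$ on $[0,1]$ is determined by its even moments. By \eqref{moments} with $r=1$, the same formula therefore holds for odd $N$. Every subsequential limit is thus $\varrho$ times $\mathrm{PD}(1)$. \qed

\section{Proof of Theorem \ref{T1}}\label{S6}

Since $|\cC_U|\le n^2$, it suffices to show that $\PP((\beta/\pi)\log|\cC_U|\ge s)\to e^{-s}$ for $0<s<T$.

\paragraph{Step 1: the lower bound.}
Let $s<s'<T$. Tile all but a vanishing fraction of $\Lambda$ by equal squares $B$ with $(\beta/\pi)\log|B|\to s'$. Theorem \ref{T2} holds for every sequence of such squares, hence uniformly over the tiles. For fixed $\eta>0$, it gives
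\[
\liminf\PP(|\cC_U|\ge\eta|B|)\ge e^{-s'}\,\EE\sum_iV_i1_{\{e^{-s'}V_i>\eta\}}.
\]
Let $\eta\to0$ and then $s'\to s$.

\paragraph{Step 2: the upper bound.}
Fix $\epsilon>0$, and let $L\ge1/\epsilon$ be as in Lemma \ref{sharp}. Put $R=e^{\pi s/(2\beta)}$ and $h=\beta R^{-2}$. By \eqref{spin} and \eqref{trace},
\begin{equation}\label{field}
\EE\prod_{\cC}\frac{(1+h)^{|\cC|}+(1-h)^{|\cC|}}2=\Big\langle\prod_x(1+h\cos\vartheta_x)\Big\rangle=\sum_{(X,q)}\Big(\frac h2\Big)^{|X|}G(X,q).
\end{equation}
Call a site of $X$ \emph{good} if it is at distance more than $2R$ from the other sites of $X$, and at least $LW$ from $\ZZ^2\setminus\Lambda$. Let $k'$ be the number of good sites. Starting from $\Lambda$, first add or remove the good sites by Lemma \ref{sharp}. Then make all other additions, and finally all other removals, by Lemma \ref{crude}. The hypothesis of Proposition \ref{P:up} follows, with $A=(1+C\epsilon)^{k'}C^{|X|-k'}$.

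Work in units of $W$, and let $\tilde R=R/W$. Let $\kappa$ be a smooth cutoff that equals $1$ for $|z|\le1/2$ and $0$ for $|z|\ge1$. Take $a=\sum_{x_j\text{ good}}q_ja_0(\cdot-x_j)$, where
\[
a_0(z)=\frac\beta\pi\,\kappa(z/\tilde R)\log\frac{\tilde R^2}{L^2+|z|^2}.
\]
The summands have disjoint supports, and
\[
-2a_0(0)+\frac1{4\beta}\int|\nabla a_0|^2=-\frac{2\beta}\pi\log\frac{\tilde R}L+O(\beta)=-s+o(1).
\]
For large $n$, Proposition \ref{P:up} thus gives $G(X,q)\le((1+C\epsilon)e^{-s})^{k'}C^{|X|-k'}$.

Join two sites of $X$ if they are within distance $2R$. There are at most $n^2(CR^2)^{j-1}$ possible components of size $j$. Summing over the components, the logarithm of \eqref{field} is at most
\[
hn^2(1+C\epsilon)e^{-s}+ChLWn+n^2\sum_{j\ge2}(Ch)^j(CR^2)^{j-1}.
\]
As $hR^2=\beta\to0$ and $W/n\to0$, this equals $hn^2((1+C\epsilon)e^{-s}+o(1))$.

Each factor on the left of \eqref{field} is at least $1$. If $|\cC|\ge(\beta h)^{-1}$, its logarithm is at least $|\cC|\log(1+h)-\log2\ge(1-o(1))h|\cC|$. Jensen's inequality now gives
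\[
\limsup\PP\big(|\cC_U|\ge(\beta h)^{-1}\big)\le(1+C\epsilon)e^{-s}.
\]
Finally, $(\beta/\pi)\log(\beta h)^{-1}\to s$. Let $\epsilon\to0$, and apply the bound with $s$ replaced by smaller values tending to $s$. This completes the proof. \qed

\end{document}
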